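# The rank 5/2 conformal block beyond formal series: entire continuation, quantum pentagon, and crossing symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Virasoro conformal block with one irregular insertion of rank $\frac52$, which is the partition function of the $H_0$ Argyres–Douglas theory, is defined as a formal series at infinite coupling $t$. We prove that for every central charge $c\ge25$ it is the asymptotic expansion of a canonical entire function of $t$. Multiplied by its one-loop factor, this function is square integrable in the momentum. The rotation $t\mapsto e^{2\pi i/5}t$ acts on it exactly by the Fourier transform followed by division by Faddeev's quantum dilogarithm. Consequently the irregular Liouville correlator converges for all $t$, including the conformal point, and is crossing symmetric. The proof uses the Stokes multipliers of the BPZ equation, which represent the modular double of the quantum $A_2$ cluster algebra on entire functions.

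## 1 Introduction

### 1.1 Motivation

Iorgov, Iwaki, Lisovyy and Zhuravlov [IILZ] compared three constructions of the series from which the Painlevé I tau function is built: an irregular conformal block [PP], topological recursion, and the Argyres–Douglas partition function [BLMST]. Their conjectures relating these formal series have since been proved by Cheng, Haghighat and Senghaas [CHS].

A formal series at $t=\infty$ does not define the theory at finite $t$, and in particular not at the conformal point $t=0$. For $c=1$, Painlevé theory fills this gap. The Fourier coefficients of the tau function are entire [IILZ, §2], and the expansions on the five canonical rays are connected by the formula of [LR].

The unitary range $c\ge25$ is the one relevant to the partition function on a four-sphere or ellipsoid. Gaiotto and Teschner [GT] proposed that such partition functions are Liouville correlators with irregular singularities, governed by quantum Teichmüller theory. In rank $\frac52$ this proposal needs three facts:

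- the block is an actual function of $t$;
- its squared modulus is integrable in the momentum;
- the integral does not depend on which of the five rays was used to define the block.

We prove all three.

### 1.2 Entire conformal blocks and the connection formula

Put $Q=b+b^{-1}$, $c=1+6Q^2$, $q=e^{i\pi b^2}$ and $\omega=e^{2\pi i/5}$.

Let $\mathcal V_\nu$ be the Virasoro module induced from a vector $|J\rangle$ on which $L_2,L_3,L_4$ act by $-\nu,0,\frac14$ and the higher modes by zero. Let $\langle0|$ be the functional with $\langle0|J\rangle=1$ and $\langle0|L_n=0$ for $n\le1$. By [IILZ, Theorem 3.4], there is a unique $|\Psi\rangle\in\mathcal V_\nu[[\varepsilon]]$ with $\langle0|\Psi\rangle=1$ on which $L_3,L_4,L_5$ act by $0,\frac14,\varepsilon$ and the higher modes by zero. The formal block is defined by
$$30\varepsilon^3\partial_\varepsilon\ln\mathcal F(\varepsilon|\nu)=\langle0|(L_2+\nu)|\Psi\rangle,\qquad \mathcal F=\varepsilon^{\nu^2+\frac1{30}-\frac{7(c-1)}{360}}\bigl(1+O(\varepsilon^2)\bigr).\tag{1.1}$$
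We use the variables
$$t=-3r^2,\qquad s=\tfrac{24\sqrt3}{5}r^{5/2},\qquad \varepsilon^{-2}=60s,\qquad \widehat{\mathcal Z}(t|p)=e^{-\frac{5}{144}s^2-ps}\,\mathcal F(\varepsilon|-p).$$

A degenerate field in the presence of this singularity obeys the BPZ equation, which is also the quantum Painlevé I equation:
$$b^{-2}\partial_x^2\psi=(U(x)-\partial_t)\psi,\qquad U(x)=x^3+tx.\tag{1.2}$$
Its five Stokes multipliers are operators $v_j$, $j\in\mathbb Z/5$, acting on functions of $t$. They are constructed in Section 2. A tilde denotes the replacement $b\mapsto b^{-1}$. An entire function has *finite type* if it is $O(e^{M|t|^{5/2}})$ for some $M$.

Let $\Gamma_b$ be the double gamma function, and put
$$\Phi_b(x)=e^{i\pi x^2/2}\,\frac{\Gamma_b(Q/2+ix)}{\Gamma_b(Q/2-ix)}.$$
This is Faddeev's quantum dilogarithm up to a constant phase.

**Theorem 1.1.** *Let $b>0$. For each $p\in\mathbb C$ there is a unique entire function $\mathcal Z(t|p)$ of finite type such that $v_0\mathcal Z=e^{2\pi bp}\mathcal Z$ and $\mathcal Z\simeq\widehat{\mathcal Z}$ to all orders as $t\to\infty$ in a sector around the negative axis. It is entire in $(t,p)$ and invariant under $b\mapsto b^{-1}$. The function*
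$$\mathcal T(t|p)=e^{-i\pi p^2/4}\,\Gamma_b\bigl(\tfrac Q2-ip\bigr)\,\mathcal Z(t|p)$$
*has the following properties.*

*(i) The equations below hold, together with their counterparts for $b^{-1}$:*
$$v_0\mathcal T(p)=e^{2\pi bp}\mathcal T(p),\qquad v_1\mathcal T(p)=\mathcal T(p+ib),\qquad v_{-1}\mathcal T(p)=(1+q^{-1}e^{2\pi bp})\,\mathcal T(p-ib).\tag{1.3}$$

*(ii) There are $C,M$ such that, for all $t\in\mathbb C$ and $p\in\mathbb R$,*
$$|\mathcal T(t|p)|\le Ce^{M|t|^{5/2}}\begin{cases}e^{-2p^2},&p\ge0,\\ e^{\pi Qp},&p\le0.\end{cases}\tag{1.4}$$

*(iii) There is a constant $\zeta_b$ with $|\zeta_b|=1$ such that, for all $t\in\mathbb C$ and $x\in\mathbb R$,*
$$\mathcal T(\omega t|x)=\frac{\zeta_b}{\Phi_b(x)}\int_{\mathbb R}e^{2\pi ipx}\,\mathcal T(t|p)\,dp.\tag{1.5}$$

The operator in (1.5) is, up to conventions, the unitary operator representing the rotation of an ideal pentagon in quantum Teichmüller theory [FKV, G]. Since $|\Gamma_b(Q/2-ip)|^{-2}=\Upsilon_b(Q/2+ip)$, we obtain:

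**Corollary 1.2** (crossing symmetry)**.** *The integral*
$$Z_b(t,\bar t)=\int_{\mathbb R}\frac{|\mathcal Z(t|p)|^2}{\Upsilon_b(Q/2+ip)}\,dp$$
*converges for every $t\in\mathbb C$, is real analytic in $t$, and is invariant under $t\mapsto\omega t$.*

### 1.3 Comments on related works

The existence of formal irregular vectors of all ranks is due to Nagoya [N2]. Formal strong-coupling expansions for quantum Painlevé equations are studied in [GMS, BST]. Dilogarithmic Stokes automorphisms were proposed at the level of transseries in [IM, AMP]; see also [IT] for $c=1$ under summability assumptions. In contrast, (1.5) is an absolutely convergent identity between entire functions.

The pentagon relations below quantize Sibuya's relations for the cubic oscillator [S]. The idea of determining a crossing kernel from the two commuting families of difference equations produced by degenerate fields comes from Teschner's work on regular blocks, see [T]. Lemma 2.1 is an instance of Ovsyannikov's method, and Lemma 2.4 is in the spirit of Aoki's calculus of operators of infinite order [A]. The commutator in Section 2.3 is of the type used by Dubédat [D].

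### 1.4 Further questions

We do not evaluate the phase $\zeta_b$. We do not prove that the vectors $\mathcal T(t|\cdot)$ span $L^2(\mathbb R)$, or that $Z_b$ has no zeros. The range $c\le1$ and higher ranks are not treated.

### 1.5 Outline of the paper

Section 2 constructs the Stokes multipliers. Section 3 shows that $\widehat{\mathcal Z}$ is a formal eigenfunction of $v_0$, and Section 4 turns it into an entire one by a maximum principle. Section 5 proves (1.3), and Section 6 proves (1.4) and (1.5). Two computations are placed in the appendices.

Throughout, $b$ varies in a small *complex* disc around a fixed $b_0>0$, which is shrunk when necessary. Non-real $b$ is needed because the shifts $ib$ and $i/b$ then generate a lattice.

## 2 Quantum Stokes multipliers

### 2.1 A Volterra lemma

Consider, along an oriented path $\Gamma$ in the $x$-plane, the equation
$$\phi''+2\mathsf k\phi'=\Bigl(r_0+\sum_i r_i\partial_{t_i}\Bigr)\phi+g.\tag{2.1}$$
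The coefficients are holomorphic in parameters $t_i$ ranging over a polydisc of radii $2\varrho_i$. Call $\Gamma$ *progressive* if $\operatorname{Re}(\mathsf k\,dx)\ge\delta|\mathsf k\,dx|$ and $|\mathsf k'|\le\delta|\mathsf k|^2$ for some $\delta>0$. Put $I(h)=\int_\Gamma\sup_{t}|h/\mathsf k|\,|dx|$.

**Lemma 2.1.** *Let $\Gamma$ be progressive, let $I(r_0)$ and $I(g)$ be finite, and let $\sum I(r_i)/\varrho_i\le\delta/6$. On the polydisc of radii $\varrho_i$, equation (2.1) has a solution with any prescribed bounded holomorphic initial value $f$, and*
$$|\phi|\le C_\delta\, e^{2I(r_0)/\delta}\bigl(\sup|f|+I(g)\bigr).$$
*If $\Gamma$ starts at infinity, this is the only bounded solution with limit $f$. At a finite initial point one may also prescribe $\phi'$, adding $\sup|\phi'/\mathsf k|$ to the data. If $\Gamma$ ends at infinity, $\phi$ has a limit there.*

*Proof.* The Volterra kernel is $\int_{x'}^x\exp(-2\int_{x'}^{x''}\mathsf k)\,dx''$. Differentiating $|\mathsf k|^{-1}e^{-2\delta\int|\mathsf k\,dx|}$ along $\Gamma$ shows that it is bounded by $1/(\delta|\mathsf k(x')|)$. In the $n$th iterate, estimate each $\partial_{t_i}$ by Cauchy's inequality with radius $\varrho_i/n$. The ordered integrations give the factor
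$$\frac{(I(r_0)/\delta+n/6)^n}{n!}\le 2^{-n}e^{n/3}e^{2I(r_0)/\delta},$$
which is summable. Nonconstant solutions of $\phi''+2\mathsf k\phi'=0$ are unbounded at an infinite initial end. Hence every bounded solution satisfies the integral equation, which gives uniqueness. The final limit exists by dominated convergence. ∎

### 2.2 Canonical solutions and pentagon relations

On a segment of length $\ell$, the $n$th Picard iterate for (1.2) is bounded by a multiple of $|b\ell|^{2n}(\sup|U|+n/\varrho)^n/(2n)!$, with $\varrho>0$ arbitrary. So the Cauchy problem in $x$ has a unique solution, entire in $x$, with no loss of domain in $t$.

On the universal cover of $\mathbb C^*$ put
$$\mathsf x_k=(-1)^kx^{1/2},\qquad E_k=i^kx^{-\rho}\exp\bigl(-b(\tfrac25\mathsf x_k^5+t\mathsf x_k)\bigr),\qquad\rho=\tfrac34+\tfrac{b^2}2.$$
The substitution $\psi=E_k\phi$ gives (2.1) with $\mathsf k=E_k'/E_k$, $r_t=-b^2$ and $r_0=O((1+|t|^2)/|x|)$. Lemma 2.1 now yields two things.

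- For each $F(t)$ there is a unique solution $\psi_k[F]\sim E_kF$ on the ray $\arg x=2\pi k/5$. The asymptotics persists for $|\arg x-2\pi k/5|\le\pi/2$, as one sees using polygonal paths in the $x^{5/2}$-plane.
- Every solution has a dominant coefficient $d_k\psi=\lim\psi/E_{k-1}$ on that ray.

Thus $d_k\psi_{k\mp1}[F]=\pm F$ and $d_k\psi_k[F]=0$. Define
$$V_kF=d_{k+1}\psi_{k-1}[F],\qquad v_j=V_{2j},\qquad (\mathsf RF)(t)=F(\omega t).$$

**Proposition 2.2.** *Every solution equals $\psi_k[d_{k+1}\psi]-\psi_{k+1}[d_k\psi]$. In particular,*
$$\psi_{k-1}[F]+\psi_{k+1}[F]=\psi_k[V_kF].\tag{2.2}$$
*Moreover,*
$$v_{j-1}v_{j+1}=1+qv_j,\qquad v_{j+1}v_{j-1}=1+q^{-1}v_j,\qquad v_j=\mathsf R^jv_0\mathsf R^{-j},\tag{2.3}$$
*and for every $\Lambda\ge1+|t|^{5/4}$,*
$$|v_jF(t)|\le e^{C\Lambda}\sup_{|t'-t|\le\Lambda^{-1/5}}|F(t')|.\tag{2.4}$$

*Proof.* Replace $\partial_t$ by $\hbar\partial_t$ and $\rho$ by $\frac34+\frac{\hbar b^2}{2}$, keeping the Cauchy data of $\psi$ fixed. All the constructions above are entire in $\hbar$. The difference between $\psi$ and its claimed decomposition is killed by $d_k$ and $d_{k+1}$. Its lowest nonzero Taylor coefficient in $\hbar$ would solve $\psi''=b^2U\psi$ and be subdominant in two adjacent sectors, which is impossible. This proves the decomposition and (2.2).

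The form of $E_k$ gives $\psi_{k+5}=-q^{-1}\psi_k$. Expand $\psi_3$ and $\psi_{-2}$ in terms of $\psi_0,\psi_1$ by (2.2) and compare coefficients. This gives $V_1V_2=1+q^{-1}V_{-1}$ and $V_0V_{-1}=1+qV_2$, and likewise with all indices shifted. The symmetry $(x,t)\mapsto(\omega x,\omega^2t)$ of (1.2) gives $V_k=\mathsf R^{-2k}V_0\mathsf R^{2k}$. These are the relations (2.3).

For (2.4), use Lemma 2.1 on $|x|\ge C\Lambda^{2/5}$ and the Picard bound on the remaining disc. ∎

The same argument gives the bound (2.4) for the Cauchy data of $\psi_k[F]$ in terms of $F$, and for $d_k\psi$ in terms of the Cauchy data of $\psi$. Also, computing $v_1v_{-1}v_1$ in two ways gives $v_0v_1=q^2v_1v_0$.

### 2.3 Modular duality

**Proposition 2.3.** *$V_k\widetilde V_j=\widetilde V_jV_k$ for all $j,k$.*

*Proof.* Put $h=(x-y)^{-1}$. The equations for two degenerate fields are $P\chi=\widetilde P\chi=0$, where
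$$P=b^{-2}\partial_x^2+h(\partial_y-b^{-2}\partial_x)-U(x)+\partial_t,\qquad \widetilde P=b^2\partial_y^2+h(b^2\partial_y-\partial_x)-U(y)+\partial_t.$$
Direct computation gives $[P,\widetilde P]=2h^2(P-\widetilde P)$. For a joint solution, the vector $\mathbf u=\bigl(\chi,\;h(b\chi_y-b^{-1}\chi_x)\bigr)^T$ satisfies
$$b^{-2}\mathbf u_{xx}=(U(x)-\partial_t)\mathbf u-b^{-1}\begin{pmatrix}0&1\\2x+y&0\end{pmatrix}\mathbf u.$$
Hence joint solutions extend to all $x$, with no singularity at $x=y$.

Let $\tilde\psi(y,t)$ solve (1.2) for $b^{-1}$. Put $\chi=\mathsf x_kE_k\phi$ and regard both $t$ and $y$ as parameters, ranging over bounded sets. Then $P\chi=0$ takes the form (2.1) with $r_0=O(|x|^{-1/2})$. Let $\mathcal X_k\tilde\psi$ be its solution with $\phi\to\tilde\psi$. The function $\widetilde P\mathcal X_k\tilde\psi$ is killed by $P+2h^2$. Its boundary value is $(b^2\partial_y^2-U(y)+\partial_t)\tilde\psi=0$, so it vanishes by the uniqueness in Lemma 2.1. Thus $\mathcal X_k\tilde\psi$ is a joint solution. Define $\mathcal Y_j\psi$ symmetrically, with $\mathsf y_j=(-1)^jy^{1/2}$.

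We claim that
$$\mathcal X_k\tilde\psi_j[F]=\mathcal Y_j\psi_k[F]=:\chi_{kj}[F].$$
Let $x$ and $y$ be large and lie in thin subsectors of sectors $k$ and $j$ with different directions. Write the left side as $(\mathsf x_k+\mathsf y_j)E_k\widetilde E_j\phi$. In $P\chi=0$ the growing terms cancel, because
$$\frac{\mathsf x^3-\mathsf y^3}{\mathsf x^2-\mathsf y^2}-\mathsf y=\frac{\mathsf x^2}{\mathsf x+\mathsf y}.$$
We obtain (2.1) with $r_t=-b^2$, $r_y=-b^2h$ and $r_0=O(1/|x|)$, uniformly in $y$. As $y\to\infty$, the coefficients tend to those of Section 2.2 and the initial value tends to $F$. By dominated convergence in the Volterra series, $\phi\to\psi_k[F]/E_k$. This is the boundary condition defining the right side, so the claim follows.

By linearity of $\mathcal Y_j$ and $\mathcal X_k$, the functions $\chi_{kj}$ satisfy (2.2) in each index. Summing the four functions $\chi_{k\pm1,j\pm1}[F]$ in the two possible orders gives $\chi_{kj}[V_k\widetilde V_jF]=\chi_{kj}[\widetilde V_jV_kF]$. ∎

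### 2.4 Symbols and a maximum principle

Write $u$ for the symbol of $\partial_t$. The critical values of $U$ are $\pm2r^3$. Fix a small $\gamma_0>0$, and let $\mathcal C$ be the union of the two sets
$$\bigl\{|\arg(-t)|<\gamma_0,\ |\arg(u+2r^3)|<\tfrac{7\pi}{10}\bigr\},\qquad \bigl\{|t|^{3/2}<\gamma_0|u|,\ |\arg u|<\tfrac{7\pi}{10}\bigr\}.$$
A *closed cone* is a subset of $\mathcal C$ that is invariant under, and compact modulo, the scalings $(t,u)\mapsto(\ell^2t,\ell^3u)$, $\ell>0$.

Let $\Gamma$ be the contour $x=x_0+\ell e^{\pm2\pi i/5}$, $\ell\ge0$, oriented upwards. Take $x_0=r$ on the first set and $x_0=0$ on the second. On the first set,
$$(U-u)\,(dx/d\ell)^2=\ell^3+3r\ell^2e^{\mp2\pi i/5}+(u+2r^3)e^{\mp i\pi/5}.$$
The three terms lie in a convex sector that avoids the negative axis. The second set is a small perturbation of the case $t=0$. Hence there is a branch of the square root for which $b\sqrt{U-u}\,dx$ stays in a closed subsector of the right half-plane along $\Gamma$.

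Define $2\pi a(t,u)=\int_\Gamma\sqrt{U-u}\,dx$, discarding the divergent half-integer powers of $x$ at both ends. Then $\partial_ua$ is the elliptic period that is regular at $u=2r^3$. At that point, elementary integration gives $a=0$ and $\partial_ua=1/(2\sqrt{3r})$. The Picard–Fuchs equation therefore gives
$$a=sA(\xi/s),\qquad \xi=\frac{u-2r^3}{2\sqrt{3r}},\qquad A(y)=y\,{}_2F_1\bigl(\tfrac16,\tfrac56;2;-y/y_*\bigr),\qquad y_*=\tfrac5{36}.\tag{2.5}$$
In particular, $a(0,u)$ is a positive multiple of $u^{5/6}$. Note that $e^{-5s^2/144-\xi s}$ has logarithmic $t$-derivative $u$.

By Euler's integral, $A(y)/y$ is an average of the functions $(1+\tau y/y_*)^{-1/6}$, $0<\tau<1$. This has two consequences. First,
$$\arg a\ \text{ lies between }\arg s\text{ and }\arg\xi.\tag{2.6}$$
Second, $a$ is an integral of $s-\upsilon s^2/(\xi+\upsilon s)$ against a positive measure on $\upsilon\ge y_*$. Since $\operatorname{Re}(s^2/z)\le(\operatorname{Re}s)^2/\operatorname{Re}z$ for $\operatorname{Re}z>0$, it follows that
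$$\operatorname{Re}a\ge\sigma A(\operatorname{Re}\xi/\sigma)\qquad\text{if }\ \sigma=\operatorname{Re}s>0,\ \ \operatorname{Re}\xi>-y_*\sigma.\tag{2.7}$$

**Lemma 2.4.** *Let $(t_0,u)$ lie in a closed cone, with $\Lambda=|t_0|^{5/4}+|u|^{5/6}$ large. Let $D$ be the disc $|t-t_0|\le\varrho\Lambda^{-1/5}$, where $\varrho$ is any sufficiently large constant. Let $F=e^{u(t-t_0)}f$, and let $\|f\|$ be the supremum of $|f|$ on the concentric disc $4D$. Then on $D$*
$$v_0F=e^{u(t-t_0)}\,e^{2\pi b(a+(t-t_0)\partial_ta)}\Bigl(\alpha f(t+2\pi b\,\partial_ua)+O(\|f\|/\Lambda)\Bigr).$$
*Here $a$ and its derivatives are evaluated at $(t_0,u)$, and $\alpha(t_0,u)$ is smooth, nonvanishing and scale invariant.*

*Proof.* Put $x=\Lambda^{2/5}X$, $t=t_0+\Lambda^{-1/5}\tau$ and $Y^2=\Lambda^{-6/5}(x^3+t_0x-u)$. After removing the factor $e^{u(t-t_0)}$, equation (1.2) reads
$$b^{-2}\psi_{XX}=\bigl(\Lambda^2Y^2+\Lambda(\tau X-\partial_\tau)\bigr)\psi.$$
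Let $\theta=\int dX/2Y$ and $J=\int X\,dX/2Y$, integrated from the lower end of $\Gamma$ with the same regularization as before. Put
$$\mathsf k=b\Lambda Y+\mathsf k_1,\qquad \mathsf k_1=\frac{b\tau X-b^2J-Y'}{2Y}.$$
Write $\psi=e^{\int\mathsf k}\phi$, with $e^{\int\mathsf k}\sim E_{-1}$ at the lower end. At the upper end, $e^{\int\mathsf k}/E_0$ tends to $\alpha e^{2\pi b(a+(t-t_0)\partial_ta)}$. The equation becomes
$$\phi''+2\mathsf k\phi'=-b^2\Lambda\partial_\tau\phi-(\mathsf k_1^2+\mathsf k_1')\phi.$$
The function $f(\tau-b\theta)$ solves it up to an error $O(\|f\|)$, while $|\mathsf k|\asymp\Lambda(1+|X|)^{3/2}$. Apply Lemma 2.1 to the difference. ∎

**Corollary 2.5.** *Let $W$ be a real $C^{1,1}$ function whose second derivatives are $O(\Lambda^{2/5})$ on $4D$, and let $u=2\partial W(t_0)$. Suppose $|F|e^{-W}\le m$ on $4D$, with equality at $t_0$. Then $|v_0F|\le Cm\,e^W|e^{2\pi ba}|$ on $D$. At the point $t'=t_0-2\pi b\,\partial_ua$, the reverse inequality holds with $C^{-1}$ in place of $C$.*

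Indeed, in this situation $\|f\|\le C|f(t_0)|$. By (2.3), both statements hold for $v_j$ with $a(\omega^jt,\omega^{-j}u)$ in place of $a$.

## 3 The formal eigenfunction

Put $x=r(2+3z^2)$ and $\lambda=e^{2\pi bp}$. We look for a solution of (1.2) of the form
$$\hat\psi=e^{-\frac5{144}s^2-ps-\frac{bs}4(3z^5+5z^3)}\,\phi_0\,g,\qquad \phi_0=z^{-1/2}(1+z^2)^{-\frac{1+b^2}2}\Bigl(\frac{z+i}{z-i}\Bigr)^{ibp}.\tag{3.1}$$
Substitution gives
$$(1+z^2)\partial_zg+2b\,\partial_sg=s^{-1}\mathcal Lg,\qquad \mathcal L=\frac{2}{15b}\,\phi_0^{-1}\Bigl[(z^{-1}\partial_z)^2+b^2(2+3z^2)z^{-1}\partial_z\Bigr]\phi_0.\tag{3.2}$$
The operator $\mathcal L$ has rational coefficients and preserves regularity at $z=\infty$. For $g=s^\kappa\sum_{k\ge0}s^{-k}g_k(z)$ with $g_0=1$, we get
$$g_k'=\frac{(\mathcal L-2b(\kappa-k+1))\,g_{k-1}}{1+z^2}.$$
We require the residue at $z=i$ to vanish. For $k=1$ this fixes $\kappa$, and for $k\ge2$ it fixes the integration constant in $g_{k-1}$. Each $g_k$ is then polynomial in $p$ and holomorphic near $z=\infty$. In the upper half-plane its only singularity is a pole of order at most $2k$ at $i$.

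The boundary value of $\hat\psi$ at $x=\infty$ is $\widehat F=(3r)^\rho e^{-5s^2/144-ps}g(\infty,s)$.

**Proposition 3.1.** *$\widehat F$ is a constant multiple of $\widehat{\mathcal Z}(t|p)$.*

The proof is in Appendix A.

**Proposition 3.2.** *Let $F_N$ be the truncation of $\widehat{\mathcal Z}$ at relative order $s^{-N}$. Then $v_0F_N=\lambda F_N(1+O(s^{-N}))$ for $|\arg(-t)|\le\gamma_0/2$, locally uniformly in $p$.*

*Proof.* In the $z$-plane, $\Gamma$ runs from $\arg z\approx4\pi/5$ to $\arg z\approx\pi/5$ and passes below $i$. Normalize $\phi_0\sim z^{-2\rho}$ at the first end, where $\hat\psi\sim-q^{-1}E_{-1}\widehat F$. Continuation along $\Gamma$ differs from continuation along a large arc by one positive loop around $i$, which multiplies $\phi_0$ by $-q^{-1}\lambda$. So $\hat\psi\sim-q^{-1}\lambda E_0\widehat F$ at the other end.

Now truncate $\hat\psi$ and use the gauge of Lemma 2.4 with $u=2r^3$. The truncation solves the equation up to a source $O(s^{-N})$, and Lemma 2.1 bounds its difference from the exact solution. ∎

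## 4 Entire conformal blocks

### 4.1 A weighted estimate

Put $\langle p\rangle=1+|p|$. For $|s|\ge L_0\langle p\rangle$ with $L_0$ large, define $w(s,p)$ by
$$sA(-\partial_sw/s)=p,\qquad w=-ps-\tfrac{p^2}2\ln 60s+O(p^3/s).$$
Fix $0<\gamma<\gamma_0/8$ and assume $|\arg b|\le\gamma/10$. Choose large constants $M,N,L$, in this order and independently of $p$. Define $t_*>0$ by $s(-t_*)=L\langle p\rangle$, and set
$$\Sigma=\{|\arg(-t-t_*)|\le\gamma\},\qquad \Sigma'=\{|\arg(-t)|\le2\gamma,\ |t|\ge t_*/2\},\qquad \Lambda=(|t|^2+t_*^2)^{5/8}.$$
Let $\vartheta$ be a cutoff with scale-invariant derivative bounds. It equals $1$ on a proportional neighbourhood of $\Sigma'$ and is supported in $|\arg(-t)|<3\gamma$, $|t|>t_*/4$. Our weight is
$$W=\vartheta\operatorname{Re}\Bigl(-\tfrac5{144}s^2+w+\tfrac{p^2}2\ln\langle p\rangle-N\ln s+\frac{N\langle p\rangle^2}s\Bigr)+\Theta,\qquad \Theta=M\operatorname{dist}(t,\Sigma)^{5/2}.$$
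Write $\|F\|_W=\sup|F|e^{-W}$.

**Lemma 4.1.** *If $F$ is entire and $\ln|F|\le W+o(\Lambda^2)$, then*
$$\|F\|_W\le\Bigl\|\frac{v_0F}{\lambda(1+\Lambda^{-1})}\Bigr\|_W.\tag{4.1}$$

*Proof.* Suppose first that $|F|e^{-W}$ attains its maximum $m$ at $t_0$. We show that $|v_0F|\ge m|\lambda|(1+\Lambda^{-1})e^W$ at the point $t'$ of Corollary 2.5. Note that $|\arg\partial\Theta|\le\pi/2-\gamma$.

*Outside $\Sigma'$.* For $M$ large, $\Theta$ dominates the gradient of $W$. Hence $|u|\gg\Lambda^{6/5}$ and $|\arg u|<\pi/2$. So $\operatorname{Re}b(a-p)\ge c\Lambda$, and Corollary 2.5 suffices.

*Inside $\Sigma'$.* The frequency $\xi$ in (2.5) splits as $\xi_0+\xi_1+\xi_2$. Here $\xi_0=-\partial_sw$ and $\xi_1=N/s+N\langle p\rangle^2/s^2$, while $\xi_2$ comes from $\Theta$ and satisfies $|\arg\xi_2|\le\frac\pi2-\frac\gamma2$. Fix a small $\eta>0$. If $|\xi_2|\ge\eta|s|$, then (2.6) again gives $\operatorname{Re}b(a-p)\ge c\Lambda$ for $L$ large.

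There remains the case $|\xi_2|\le\eta|s|$. Let $s_0,s'$ correspond to $t_0,t'$, and put $y=\xi/s_0$. Then $s'-s_0=2\pi bA'(y)+O(1/s_0)$. Writing $F=e^{-5s^2/144-\xi(s-s_0)}f$, Lemma 2.4 becomes
$$v_0F(s')=e^{-\frac5{144}s'^2-\xi(s'-s_0)}\,e^{2\pi bs_0A(y)}\bigl(\alpha_1f(s_0)+O(\|f\|/s_0)\bigr),\tag{4.2}$$
where $\alpha_1$ is a smooth function of $y$ and $\arg s_0$.

To find $\alpha_1$, apply (4.2) to the truncations of Proposition 3.2, with $\xi=\xi_0$, $p$ fixed and $s_0\to\infty$. We obtain $|\alpha_1-1|\le C/|s_0|$ at $y\sim p/s_0$, with $C$ independent of $p$. Since $p$ is arbitrary, $\alpha_1=1+O(y^2)$.

Return to the maximum point, where $\|f\|\le C_M|f(s_0)|$. Taylor expansion in (4.2), together with $s_0A(\xi_0/s_0)=p$, gives
$$\ln\frac{|v_0F(s')|}{m|\lambda|e^{W(s')}}\ge\operatorname{Re}\bigl(\xi_1(s'-s_0)\bigr)+\Theta(s_0)-\Theta(s')-C\frac{|\xi_2|^2}{|s_0|}-C_M\Bigl(\frac1{|s_0|}+\frac{\langle p\rangle^2}{|s_0|^2}\Bigr).$$
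The step from $t_0$ to $t'$ has a direction interior to the cone $\Sigma$, so $\Theta$ does not increase along it. If $s_0$ is at distance at least $1$ from $\Sigma$ in the $s$-plane, $\Theta$ drops by at least $c|\xi_2|$, which absorbs the $\xi_2$ term for $\eta$ small. Otherwise $|\xi_2|\le1$. For $N$ large, the first term exceeds the remaining errors by $\Lambda^{-1}$.

In general, apply this argument to $W+\epsilon\Lambda^2$, for which the maximum is attained. The perturbation changes the logarithmic estimates by $O(\epsilon\Lambda)$. The extra factor $e^{\epsilon\Lambda^2}$ at $t'$ compensates for this. Let $\epsilon\to0$. ∎

In particular,
$$v_0F=\lambda F,\quad F=o(e^W)\quad\Longrightarrow\quad F=0.\tag{4.3}$$

### 4.2 Inverting the Stokes multiplier

**Lemma 4.2.** *There is a linear operator $K$, holomorphic in $b$ and independent of $W$, such that $v_0KG=G$ and $\ln|KG|\le W+O(\Lambda)$ for all entire $G$ with $\|G\|_W<\infty$.*

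*Proof.* Let $\Gamma_0$ consist of the rays $\arg x=\pm2\pi/5$, with the corner rounded inside the sector between them. Let $\vartheta_0$ be a smooth step function on $\Gamma_0$, equal to $0$ on the lower end and $1$ on the upper end. The function $\psi=\vartheta_0\psi_0[G]+\phi$ solves (1.2) if
$$\partial_t\phi=(-b^{-2}\partial_x^2+x^3+tx)\phi+g,$$
where the source $g$ has compact support in $x$ and is $O(e^{W+C\Lambda})$.

On $L^2(\Gamma_0)$, the operator $b^{-2}\partial_x^2-x^3$ is defined by a sectorial form, relative to which $x$ has bound zero. The equation therefore has a forward evolution along horizontal lines in the $t$-plane, depending holomorphically on the line and on $b$ [Ta]. Its growth rate is at most $C+\sup_{\Gamma_0}\operatorname{Re}U$. This is bounded for $|\arg(-t)|\le\pi/10$ and is $O(1+|t|^{3/2})$ everywhere.

Outside a compact set, $\partial W/\partial\operatorname{Re}t$ exceeds this rate by $c|t|^{3/2}$. In $\Sigma'$ the excess comes from the term $2r^3$, and elsewhere from $\Theta$. So Duhamel's integral from $\operatorname{Re}t=-\infty$ converges. It gives an entire $L^2$-valued solution $\phi=O(e^{W+C\Lambda})$.

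Since $\phi\in L^2$, we have $d_{-1}\psi=0$ and $d_1\psi=G$. By Proposition 2.2, $\psi=\psi_{-1}[F]$ with $v_0F=G$. Put $KG=F=d_0\psi$. The estimate follows from the remark after that proposition. ∎

### 4.3 Construction of the block

**Proposition 4.3.** *The function $\mathcal Z$ of Theorem 1.1 exists, is unique, and is holomorphic in $(t,p,b)$. It satisfies $\tilde v_0\mathcal Z=e^{2\pi p/b}\mathcal Z$ and is invariant under $b\mapsto b^{-1}$. Uniformly in $p$,*
$$|\langle p\rangle^{p^2/2}\mathcal Z(t|p)|\le C\Lambda^Ce^{W(t)}.\tag{4.4}$$

*Proof.* *Step 1: an approximate solution.* Write $\widehat{\mathcal Z}$ as $e^{-5s^2/144+w}$ times a power of $s$ independent of $p$, times a series in $1/s$ with coefficients polynomial in $p$. Truncate this series at a high order and multiply by $\langle p\rangle^{p^2/2}$. Call the result $G_0$.

Consider the ratio of $(v_0-\lambda)G_0$ to $\lambda\langle p\rangle^{p^2/2}e^{-5s^2/144+w}$. It is holomorphic for $|p|\le c|s|$ and bounded there by a power of $|s|$, by Lemma 2.4. For $|p|\le1$ it is $O(s^{-N-2})$, by Proposition 3.2. The three circles theorem makes it $O(s^{-N-1})$ for $|p|\le|s|^\epsilon$ with $\epsilon$ small. So it is $O(\langle p\rangle^Cs^{-N-1})$ throughout.

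*Step 2: an entire approximate solution.* Let $\vartheta_1$ be a cutoff equal to $1$ for $|\arg(-t)|\le\pi/4$, $|s|\ge2L_0\langle p\rangle$, and supported in $|\arg(-t)|<3\pi/10$, $|s|>L_0\langle p\rangle$. Solve $\bar\partial f=G_0\bar\partial\vartheta_1$ by Hörmander's estimate [H, Theorem 4.4.2]. Use the subharmonic weight equal to $-C_1\operatorname{Re}(-t)^{5/2}$ for $|\arg(-t)|\le2\pi/5$ and to $C_1|t|^{5/2}$ elsewhere.

For $C_1$ large, this weight dominates $G_0$ on the two unbounded parts of the support of $\bar\partial\vartheta_1$, and it is very negative near the axis. Hence $G=\vartheta_1G_0-f$ is entire and $O(e^{C\Lambda^2})$, with $C$ independent of $M$. For $L\gg L_0$, it differs from $G_0$ near $\Sigma'$ by $O(e^{W-c\Lambda^2})$. Outside $\Sigma'$, the term $\Theta$ dominates. Using (2.4), we get on the whole plane
$$|G|\le C\Lambda^Ce^W,\qquad |E|\le B|\lambda|\Lambda^{-1}e^W,\qquad\text{where }E=(v_0-\lambda)G,\ \ B=C\langle p\rangle^C.$$

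*Step 3: correction.* By Lemmas 4.1 and 4.2, for $0<\theta<1$ the map $F\mapsto K(\theta\lambda F-E)$ is a contraction of the ball $\|F\|_W\le B$. With the cutoffs and $\langle p\rangle$ frozen locally, its fixed points are holomorphic and locally bounded in $(t,p,b)$. Let $F$ be a Montel limit as $\theta\to1$. Then $\mathcal Z=\langle p\rangle^{-p^2/2}(G+F)$ is an eigenfunction satisfying (4.4).

*Step 4: uniqueness and duality.* Solutions built with different $N$ coincide by (4.3), applied with a smaller $N$ and a larger $L$. This gives the asymptotics to all orders.

An eigenfunction of finite type that is flat relative to $\widehat{\mathcal Z}$ in a sector is $o(e^W)$, once $\gamma$ is small and $M$ is large. It therefore vanishes, which proves uniqueness.

Finally, $\widehat{\mathcal Z}$ depends on $b$ only through $c$. By Proposition 3.2 and Lemma 2.4 for $b^{-1}$, the function $(\tilde v_0-e^{2\pi p/b})\mathcal Z$ is flat. By Proposition 2.3 it is an eigenfunction of $v_0$, so it is zero. Thus $\mathcal Z$ also satisfies the conditions that characterize it for $b^{-1}$. ∎

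## 5 Difference equations

### 5.1 Uniqueness of joint eigenfunctions

For non-real $b$, the two eigenvalue equations determine the block with no asymptotic condition.

**Proposition 5.1.** *Let $b\notin\mathbb R$ and $M>0$. For all sufficiently large real $p$, the entire solutions of*
$$v_0F=e^{2\pi bp}F,\qquad\tilde v_0F=e^{2\pi p/b}F,\qquad F=o(e^{M|t|^{5/2}})$$
*form a space of dimension at most one.*

*Proof.* We may increase $M$. If the statement fails, there are $p_n\to+\infty$ and nonzero solutions $F_n$ with $F_n(0)=0$. Define $u_n>0$ by $a(0,u_n)=p_n$, and put
$$W_n=u_n\operatorname{Re}t+M(|t|^2+u_n^{4/3})^{5/4}.$$
Let $t_n$ maximize $|F_n|e^{-W_n}$, and let $u_n'=2\partial W_n(t_n)$. Then
$$|u_n'-u_n|\ge M|t_n|\bigl(|t_n|^{1/2}+u_n^{1/3}\bigr).\tag{5.1}$$
Apply (2.4) at $t_n$ with $\Lambda=|t_n|^{5/4}+|u_n'|^{5/6}+\eta p_n$ and $\eta$ small. It gives $|t_n|^{3/2}+|u_n'|\ge cu_n$, with $c$ independent of $M$. Together with (5.1), this yields $|t_n|^{3/2}\le C|u_n'|/M$. So all the symbols are close to their values at $t=0$.

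Suppose that $\arg u_n'\in[\frac{2\pi}3,\pi]$. By (2.3),
$$\lambda v_2F_n=F_n+q^{-1}v_1F_n.$$
Corollary 2.5 applies to both $v_1$ and $v_2$. Up to small errors and a common large factor, the real parts of their exponents are at most $\cos\frac{2\pi}9$ and at least $\cos\frac\pi6$, respectively. Since $|\lambda|\ge1$, this is a contradiction. The conjugate range of arguments is excluded by $v_{-2}v_0=1+qv_{-1}$.

Hence $|\arg u_n'|\le2\pi/3$. Corollary 2.5 for $v_0$ and $\tilde v_0$ now gives $\operatorname{Re}b^{\pm1}(a(t_n,u_n')-p_n)=O(1)$. Because $b^2\notin\mathbb R$, we conclude that $a(t_n,u_n')-a(0,u_n)=O(1)$. In particular $|u_n'|\asymp u_n$. By (5.1), the same difference has modulus at least $(cM-C)u_n^{1/6}|t_n|$. Thus $t_n=O(u_n^{-1/6})$.

Put $\tau=u_n^{1/6}t$. After normalization, a subsequence of $e^{-u_nt}F_n$ converges to an entire function $f(\tau)\not\equiv0$ with $f(0)=0$. Let $a_1=\partial_ta(0,1)$ and $a_2=\partial_ua(0,1)\ne0$. By Lemma 2.4, the function $f\,e^{a_1\tau^2/2a_2}$ is multiplied by constants under the two shifts $\tau\mapsto\tau+2\pi b^{\pm1}a_2$. Its logarithmic derivative is elliptic, and the residues in a period cell sum to zero. So $f$ has no zeros, a contradiction. ∎

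### 5.2 The shift relation

By Proposition 2.3 and $v_0v_1=q^2v_1v_0$, the functions $v_1\mathcal Z(p)$ and $\mathcal Z(p+ib)$ have the same eigenvalues under $v_0$ and $\tilde v_0$. Their types are bounded uniformly in $p$. So they are proportional when $b\notin\mathbb R$ and $p+ib$ is large and positive. The constant is computed in Appendix B:
$$v_1\mathcal Z(p)=\frac{\sqrt{2\pi}\,b^{-i\mu}e^{\pi\mu/2}}{\Gamma(\frac12-i\mu)}\,\mathcal Z(p+ib),\qquad\mu=bp+\frac{ib^2}2.\tag{5.2}$$
By analyticity this holds for all $p$ and $b$.

Since $\Gamma_b(z+b)=\sqrt{2\pi}\,b^{bz-1/2}\,\Gamma_b(z)/\Gamma(bz)$, equation (5.2) says that $v_1\mathcal T(p)=\mathcal T(p+ib)$. The formula for $v_{-1}$ follows from (2.3). The dual equations follow from the symmetry $b\mapsto b^{-1}$. This proves Theorem 1.1(i).

## 6 Decay and the connection formula

Fix $H>2(b_0+b_0^{-1})$. Throughout Sections 6.1 and 6.2, $0\le\operatorname{Im}p\le H$.

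### 6.1 Gaussian scale

Let $\operatorname{Re}p=\hat pR$ with $\hat p=\pm1$, and put $\varphi(t)=R^{-2}\ln|\mathcal T(R^{4/5}t|p)|$. Limits are taken as $R\to\infty$ and $b\to b_0$. We use the standard asymptotics
$$\ln\Gamma_b(Q/2+z)=-\tfrac{z^2}2\ln z+\tfrac34z^2+O(\ln|z|),\qquad|\arg z|\le\tfrac{3\pi}4.$$
Together with (4.4), it gives $\varphi\le C(1+|t|^{5/2})$. For $|\arg s|\le\gamma$ and $s$ large, it also gives
$$\limsup\varphi\le\operatorname{Re}\bigl(-\tfrac5{144}s^2-\hat ps\bigr)-\tfrac12\ln60|s|-\tfrac34+O(1/s).\tag{6.1}$$

We propagate this bound to $t=0$ by the following consequence of Corollary 2.5.

> **Comparison principle.** Let $W$ be $C^{1,1}$ near a compact set $D$, with $(t,2\partial W)\in\mathcal C$ and $\operatorname{Re}a(t,2\partial W)>\hat p$ on $D$. Then the maximum of $\varphi-W$ on $D$ is attained within $o(1)$ of $\partial D$.

*The comparison function.* The function $A$ solves $y(y+y_*)A''+y_*A=0$, and Gauss's formula gives $A(-y_*)=-1/2\pi$. A second real solution is $B(y)=-2\pi\operatorname{Re}A(-y_*-y)$. From ${}_2F_1(\frac16,\frac56;1;1-z)=\frac1{2\pi}\ln\frac{432}z+o(1)$ we get
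$$B=1+y\ln\frac{60}{|y|}+y+o(y),\qquad A'B-AB'=1.$$
For $\sigma>0$, define $y$ by $A(y)=\hat p/\sigma$, except that $y=-y_*$ when $\hat p=-1$ and $\sigma\le2\pi$. Put
$$h(\sigma)=-\tfrac12\sigma^2\bigl(A(y)B(y)+y\bigr).$$
The Wronskian identity gives $h'=-\sigma y$, so $h$ is $C^{1,1}$. As $\sigma\to\infty$,
$$h=-\hat p\sigma-\tfrac12\ln60\sigma-\tfrac34+o(1),$$
in agreement with (6.1). Near $\sigma=0$ there are two cases. If $\hat p=-1$, then $h=y_*\sigma^2/2$. If $\hat p=1$, then $A\sim Cy^{5/6}$ gives
$$h\to-\tfrac12\lim_{y\to\infty}B/A=-\tfrac{\sqrt3\,\pi}2.$$

*Propagation along the negative axis.* Write $\sigma=\operatorname{Re}s$. Take $D=\{\delta/2\le\sigma\le S,\ |\arg s|\le\gamma\}$ and
$$W=-\tfrac5{144}\operatorname{Re}s^2+h(\sigma)-\sigma/S^2+M'\operatorname{dist}\bigl(s,\{\sigma\ge\delta,\ |\arg s|\le\gamma/2\}\bigr)^2.$$
Here $\operatorname{Re}\xi>\sigma y$, so (2.7) verifies the hypotheses. For $M'$ large, only the side $\sigma=S$ of $\partial D$ matters, and there (6.1) applies. Letting $S\to\infty$ and $\delta\to0$, we obtain, locally uniformly,
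$$\limsup\varphi\le-\tfrac5{144}\operatorname{Re}s^2+h(\operatorname{Re}s),\qquad|\arg s|\le\gamma/2,\ \ s\ne0.\tag{6.2}$$

*Propagation to a disc.* The disc $|t|\le\eta$ lies in a narrow cone opening to the left, with apex $C\eta$. Cut a slightly larger cone at $\operatorname{Re}t=-C'\eta$, so that its base lies in the sector of (6.2). On this triangle use
$$W=k\operatorname{Re}t+M'\operatorname{dist}(t,\text{smaller cone})^2.$$
The hypotheses hold with $k=C''\eta^{3/2}$ if $\hat p=-1$, and with $k$ a large constant if $\hat p=1$. On $|t|\le\eta$, the quantity $\limsup\varphi$ is therefore at most $C\eta^{5/2}$ in the first case. In the second case it is at most $-\sqrt3\,\pi/2+o(1)$ as $\eta\to0$.

Combine these estimates with $\varphi\le C(1+|t|^{5/2})$. Since $\sqrt3\,\pi/2>2$, we get the first bound in (1.4), uniformly in the strip and in $b$.

For the other side, put $\|F\|_n=\sup_{|t|\le n^{4/5}}|F|$ and $f(p)=e^{-\pi Qp}\mathcal T(p)$. We obtain a constant $M_1$ such that, for every $\eta>0$ and all $b$ sufficiently close to $b_0$,
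$$\|f(p)\|_n\le C_\eta\exp\bigl(M_1(\eta^2R^2+n^2)\bigr),\qquad-R\le\operatorname{Re}p\le0,\quad n\ge1.\tag{6.3}$$

### 6.2 The exponential tail

The relation $v_2v_0=1+q^{-1}v_1$ and its dual give
$$f(p)-f(p+ib)=e^{2\pi bp}\,v_2f(p),\qquad f(p)-f(p+i/b)=e^{2\pi p/b}\,\tilde v_2f(p).\tag{6.4}$$
By (2.4), $\|v_2F\|_n\le e^{C_0n}\|F\|_{n+1}$, and likewise for $\tilde v_2$.

Let $m(R)$ be the supremum of $e^{-2M_1n^2}\|f(p)\|_n$ over $n\ge1$ and $-R\le\operatorname{Re}p\le0$. By (6.3), $m(R)\le Ce^{CR^2}$, and the terms with $n\ge\eta R$ are bounded by a constant.

Suppose $\beta=\arg b>0$; the case $\beta<0$ is symmetric. The steps $+i/b$ and $-ib$ both increase $\operatorname{Re}p$ by at least $c\beta$, and they move in opposite vertical directions. So $O(1/\beta)$ steps, all inside the strip, lead from $\operatorname{Re}p\ge-R$ to $\operatorname{Re}p\ge1-R$.

For $n\le\eta R$, equation (6.4) shows that each step changes $e^{-2M_1n^2}\|f\|_n$ by at most $Ce^{-cR+(C_0+4M_1)n}m(R)$. Fixing $\eta$ small, we get
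$$m(R)\le\max\bigl(C,m(R-1)\bigr)+C\beta^{-1}e^{-cR/2}\,m(R).$$
For $R\ge R_1=C\ln(1/\beta)$, the last term can be absorbed, and the resulting infinite product converges. Hence
$$\sup_Rm(R)\le C\max(1,m(R_1))\le\exp\bigl(C\ln^2|\beta|\bigr).$$

For fixed $(t,p)$, the function $\ln|f|$ is subharmonic in $b$, and $\ln^2|\arg b|$ is locally integrable. The sub-mean value inequality therefore makes the bound uniform on a smaller disc, including its real points. This proves (1.4), uniformly in the strip and in $b$.

### 6.3 Proof of the connection formula

For $\operatorname{Im}x<\operatorname{Re}Q/2$, define
$$G(t|x)=\int_{\mathbb R}e^{2\pi ipx}\,\mathcal T(t|p)\,dp,$$
$$G_1(t|x)=\Phi_b(x)\,\mathcal T(\omega t|x)=e^{i\pi x^2/4}\,\Gamma_b\bigl(\tfrac Q2+ix\bigr)\,\mathcal Z(\omega t|x).$$
Both are holomorphic in $(t,x,b)$, with type in $t$ bounded independently of $x$. The function $G_1(\cdot|x)$ is never identically zero.

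Both functions satisfy
$$v_1G(x)=e^{2\pi bx}G(x),\qquad v_0G(x)=G(x-ib),\tag{6.5}$$
together with the dual equations. For $G$, this follows from (1.3) and a shift of contour. For $G_1$, it follows from $v_j\mathsf R=\mathsf Rv_{j-1}$, from (1.3), and from the identity $\Phi_b(x-ib)=(1+q^{-1}e^{2\pi bx})\Phi_b(x)$.

Let $b\notin\mathbb R$. Proposition 5.1, applied to $\mathsf R^{-1}G$ and $\mathsf R^{-1}G_1$, gives $G=k(x)G_1$ for large real $x$. By analytic continuation this holds on the whole half-plane, with $k$ holomorphic. The second equation in (6.5) and its dual make $k$ invariant under the shifts $-ib$ and $-i/b$. So $k$ is a holomorphic elliptic function, hence constant.

By continuity, $G=kG_1$ with $k$ constant also for real $b$. The Fourier transform is injective, so $k\ne0$. This proves (1.5) with $\zeta_b=1/k$.

For real $b$ and $x$ we have $|\Phi_b(x)|=1$, so $\|\mathcal T(\omega t|\cdot)\|_{L^2}=|\zeta_b|\,\|\mathcal T(t|\cdot)\|_{L^2}$. Five iterations give $|\zeta_b|=1$. This completes the proof of Theorem 1.1 and gives the invariance in Corollary 1.2. Convergence and real analyticity there follow from (1.4). ∎

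## A Proof of Proposition 3.1

We use three known results.

1. The vector $|I_\nu\rangle=\mathcal F(\varepsilon|\nu)|\Psi\rangle$ satisfies $(L_2-2\varepsilon L_1+6\varepsilon^2L_0)|I_\nu\rangle=(30\varepsilon^3\partial_\varepsilon-\nu)|I_\nu\rangle$ [CHS, Proposition 10.1]; see also [N2].

2. Put $\widetilde L_n=L_n-\frac14\delta_{n,4}$ and $\widetilde L_\mu=\prod_i\widetilde L_{\mu_i+2}$ for a partition $\mu$. The functionals $\langle0|\widetilde L_\mu$ pair triangularly and nondegenerately with the Poincaré–Birkhoff–Witt basis of $\mathcal V_\nu$ [N1, Lemma 2.22]. Hence, on $\mathcal V_{\nu'}$, there are constants $c_\mu$ with
$$\langle0|(L_2+\nu')=\sum_{\mu\ne\emptyset}c_\mu\langle0|\widetilde L_\mu.\tag{A.1}$$

3. For all $\Delta$ and $\beta$ there is a formal vertex operator $\mathsf V(v):\mathcal V_\nu\to\mathcal V_{\nu'}$, with $\nu'=\nu+2\beta$, such that
$$[L_n,\mathsf V]=\ell_n\mathsf V,\qquad \ell_n=-v^{1-n}\partial_v+(n-1)\Delta v^{-n},\qquad \mathsf V|J\rangle=v^\alpha e^{\beta v^2}\bigl(|J\rangle+O(1/v)\bigr).$$
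This is [N1, Theorem 2.12], written in the inverse of the coordinate used there. The exponent has no linear term, by the symmetry $L_n\mapsto(-1)^nL_n$.

Applying (A.1) to $|\Psi\rangle$ turns (1.1) into
$$30\varepsilon^3\partial_\varepsilon\ln\mathcal F(\varepsilon|\nu')=\sum_kc_{(3^k)}\varepsilon^k.\tag{A.2}$$
We show that the boundary value of $\hat\psi$ obeys the same equation.

*Step 1: the degenerate field.* Take $\Delta=-\frac12-\frac34b^2$, $\beta=-ib/4$ and $\nu'=-p$. The operator
$$\mathsf N=b^{-2}\mathsf V''+\sum_{n\le1}v^{n-2}L_n\mathsf V+\sum_{n\ge2}v^{n-2}\mathsf VL_n$$
is primary of weight $\Delta+2$. Applying (A.1) to $\mathsf V|J\rangle$ at relative order $v^{-2}$ shows that $\alpha-\Delta$ does not depend on $\Delta$. So a nonzero $\mathsf N|J\rangle$ would have to start with $v^{\alpha+2}$. The coefficient of that term is $4\beta^2/b^2+\frac14=0$, so $\mathsf N=0$.

It follows that $\psi=\langle0|\mathsf V|I_\nu\rangle$ solves
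$$\bigl(b^{-2}\partial_v^2+\tfrac14v^2+\varepsilon v^3+\mathcal D\bigr)\psi=0,\qquad\mathcal D=-\nu+2\varepsilon\partial_v-6\varepsilon^2(v\partial_v+\Delta)+30\varepsilon^3\partial_\varepsilon.\tag{A.3}$$
Applying (A.1) to $\mathsf V|I_\nu\rangle$ gives a second equation, with the factors in reversed order:
$$(\ell_2+\nu'+\mathcal D)\psi=\sum_\mu c_\mu\prod_i\bigl(\ell_{\mu_i+2}+\varepsilon\delta_{\mu_i,3}\bigr)\psi.\tag{A.4}$$

*Step 2: comparison with $\hat\psi$.* Put $x=-r-\varepsilon^{1/5}v$, where $r=\varepsilon^{-4/5}/12$, and multiply $\psi$ by $\varepsilon^{-\Delta/5}e^{-5s^2/144+\nu s}$. Then $\mathcal D$ becomes $\varepsilon^{2/5}(\partial_t-2r^3)$, and (A.3) becomes (1.2).

We have $1+z^2=-4\varepsilon v$, and $g_k$ has a pole of order at most $2k$. So the expansion of $\hat\psi$ at $z=i$ gives a solution of (A.3) in a space $\varepsilon^ev^\alpha e^{\beta v^2}\mathbb C((1/v))[[\varepsilon]]$.

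Such a solution is unique up to a constant. Its leading term $\chi_0$ spans the kernel of $\mathcal W=b^{-2}\partial_v^2+v^2/4-\nu$. Moreover $\chi_0$ is not in the image of $\mathcal W$, because a preimage would contain $\ln v$. Solvability at relative order $\varepsilon^2$ therefore fixes the leading exponent $e$. The difference of two solutions with the same leading term would have a larger exponent, so it vanishes.

Thus $\hat\psi$ satisfies (A.4).

*Step 3: the limit $z\to\infty$.* After conjugation by the prefactor in (3.1), $\ell_n$ is $O(\varepsilon^{n-2})$ at fixed $z$. At each order in $\varepsilon$, equation (A.4) is therefore a finite identity between meromorphic functions of $z$. It holds near $i$, hence also near $\infty$.

As $z\to\infty$, the conjugated operators $\ell_n$ with $n\ge3$ are $O(z^{5-2n})$ and drop out. On the left side, $\ell_2=-\varepsilon^{2/5}(x+r)^{-1}\partial_x+o(1)$. Its growing contribution cancels that of $\varepsilon^{2/5}\partial_t$ acting on $E_0$. In the limit,
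$$\bigl(\nu'+\varepsilon^{2/5}(\partial_t-2r^3)\bigr)\widehat F=\sum_kc_{(3^k)}\varepsilon^k\,\widehat F.$$
On functions of $t$ we have $\varepsilon^{2/5}\partial_t=30\varepsilon^3\partial_\varepsilon$. By (A.2), this is the first order equation that defines $\widehat{\mathcal Z}(t|p)$. ∎

## B The constant in (5.2)

Put $p'=p+ib$. We evaluate the identity
$$\psi_1[\mathcal Z(p)]+\psi_3[\mathcal Z(p)]=\psi_2[v_1\mathcal Z(p)]$$
near the double turning point $x=-r$, as $s\to+\infty$.

Let $\eta=1+z^2$ and $\zeta=(15bs/4)^{1/2}\eta$. Let $\mathsf D_k$ solve the Weber equation $\mathsf D''+(\zeta^2/4+\mu)\mathsf D=0$, with
$$\mathsf D_k\sim\zeta^{-1/2\pm i\mu}e^{\pm i\zeta^2/4}\qquad\text{on }\arg\zeta=2\pi k/5,$$
where the upper signs are for odd $k$. The connection formula for parabolic cylinder functions reads
$$\mathsf D_1-\mathsf D_3=\frac{i\sqrt{2\pi}\,e^{-3\pi\mu/2}}{\Gamma(\frac12-i\mu)}\,\mathsf D_2.\tag{B.1}$$

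For $k=1,2,3$, write $\psi_k$ in the form (3.1) on the ray $\arg\eta=2\pi k/5$. Use the sheet $z\sim\mathsf x_k/\sqrt{3r}$, and use $p'$ in place of $p$ when $k=2$. In the variables $(\eta,s)$, equation (3.2) for $s^{-\kappa}g$ has the form (2.1), with
$$\mathsf k\approx-\tfrac{15}8bs\,z\eta,\qquad r_s=\tfrac{15}4b^2s,\qquad r_0=O(1+|\eta|^{-2}).$$
The three rays are progressive from infinity down to $|\zeta|=Z$, for $Z$ large. On them $I(r_0)=O(Z^{-2})+o(1)$ and $I(r_s)=O(\ln s)$, whereas $s$ may vary in a disc of radius $c|s|$. By Lemma 2.1, the leading term of (3.1) describes $\psi_k$ and its derivative at $|\zeta|=Z$, with relative error $O(Z^{-2})+o(1)$.

For bounded $\zeta$, once the $s$-dependent prefactor is removed, (1.2) is the Weber equation up to a multiple of $\partial_s$ and terms $O(s^{-1/2})$. On discs of radius $c|s|$, both perturbations tend to zero in the Picard series. We let $s\to\infty$ and then $Z\to\infty$.

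At $z=i$, the exponent $-\frac{bs}4(3z^5+5z^3)$ equals $\frac{ibs}2-\frac{i\zeta^2}4+o(1)$, and $\frac{z+i}{z-i}\sim4e^{i\pi}/\eta$. The point $z=-i$ is obtained by $z\mapsto-z$. Up to a common factor, we obtain
$$\psi_k[\mathcal Z(p)]\sim i^k\,\mathcal Z(p)\,e^{-ibs/2+\pi bp}\,(60bs)^{-ibp/2}\,\mathsf D_k\qquad(k=1,3),$$
$$\psi_2[\mathcal Z(p')]\sim-\mathcal Z(p')\,e^{ibs/2-\pi bp'}\,(60bs)^{ibp'/2}\,\mathsf D_2.$$
By (1.1), $\mathcal Z(p')/\mathcal Z(p)\sim e^{-ibs}(60s)^{-i\mu}$. Substituting these expressions and (B.1) gives (5.2). ∎
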